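\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{mainth}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A short proof of the Branner-Hubbard conjecture\\ on Cantor Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a nest of puzzle pieces defined by second returns, and the
Gauss-Bonnet formula for a punctured sphere, we give a short proof of the
theorem of Qiu-Yin and Kozlovski-van Strien: a polynomial has a Cantor Julia
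set exactly when no periodic component of its filled-in Julia set contains a
critical point. The same argument shows that all wandering components are
points. Neither the Kahn-Lyubich covering lemma nor the enhanced nest of
Kozlovski, Shen and van Strien is needed.
\end{abstract}

\section{Introduction}

\noindent Let $f$ be a complex polynomial of degree $d\geqslant 2$, with
iterates $f^n$. Its filled-in Julia set is
$$K_f=\{z\in\C \mid \sup_n |f^n(z)|<\infty\},$$
and its Julia set is $J_f=\partial K_f$. Write $K_f(x)$ for the connected
component of $K_f$ through $x$. A component $K$ is \emph{critical} if $f'$
has a zero in $K$. It is \emph{periodic} if $f^n(K)=K$ for some
$n\geqslant1$, and \emph{aperiodic} otherwise. It is \emph{wandering} if
$f^n(K)$ is aperiodic for every $n\geqslant 0$.

The two extreme cases were understood by Fatou and Julia.

\begin{theoremA}[\cite{F}, \cite{J}]
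If all critical points of $f$ have bounded orbits, then $J_f$ is connected.
If none of them has a bounded orbit, then $J_f$ is a Cantor set.
\end{theoremA}

Brolin \cite{B} found that a Cantor Julia set may contain a critical point.
Branner and Hubbard explained when this happens in degree three.

\begin{theoremB}[\cite{BH}]
Suppose that $d=3$ and that $K_f$ contains one critical point $c$, the other
one escaping. Then $J_f$ is a Cantor set precisely when $K_f(c)$ is
aperiodic.
\end{theoremB}

They conjectured that the same criterion holds in every degree. The
conjecture was proved by Qiu and Yin \cite{QY} and, independently, by
Kozlovski and van Strien \cite{KS}. Both proofs separate the critical points
according to their type of recurrence. In the persistently recurrent case,
they apply the covering lemma of Kahn and Lyubich \cite{KL} to the enhanced
nest of Kozlovski, Shen and van Strien \cite{KSS}, and obtain a uniform lower
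bound for the moduli of a sequence of annuli. Later accounts of this method
are \cite{PQRTY} and \cite{CDKS}.

Recently Ye \cite{Ye} proved Sullivan's theorem on wandering domains by
counting hyperbolic area. Drach \cite{Dr} then used hyperbolic area to
reprove the covering lemma. This shortens the analytic input of the proofs
above, but their combinatorial part and the derivation of the bounds for
moduli are still required.

Our aim is to give a direct proof of the conjecture.

\begin{mainth}
Let $f$ be a complex polynomial of degree $d\geqslant2$. Then $J_f$ is a
Cantor set if and only if every critical component of $K_f$ is aperiodic.
\end{mainth}

The proof has two ingredients. The first is a nest of pieces around a given
wandering component $K$, such that the $k$-th piece meets critical points
$O(k)$ times on its way to depth zero. It comes from a single operation,
the passage to a second return domain, applied along the orbit of $K$
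itself. The second is an area estimate whose loss is linear in the number
of critical values. If $K$ is not a point, the two together give numbers
$a_k\to\infty$ with
$$a_k\leqslant C^k,\qquad a_{k+1}\geqslant a_k+\frac{a_k^2}{Ck},$$
and no such sequence exists. The simplification comes from tolerating the
factor $k$ in the second inequality. We do not obtain, and do not need, the
uniform bounds of \cite{QY} and \cite{KS}.

Several ideas are borrowed. The puzzle is that of \cite{BH}. Doubling return
times by pull-backs of bounded degree is an idea of \cite{KSS}, where it is
done with last successors of critical pieces; see also \cite[Lemma 2]{QY}.
The finiteness in Lemma \ref{returns} is a form of persistent recurrence, and
a similar statement is used in \cite{GP}. Playing the small degree on an
inner disk against the large degree on an outer one is the idea of
\cite{KL}. Lemma \ref{area} implements it by puncturing at the critical
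values and applying Gauss-Bonnet, as in \cite{Ye} and \cite{Dr}. What appears
to be new is the way these are combined, through Proposition \ref{nest} and
the growth inequality of Lemma \ref{growth}. No result of the papers
mentioned so far is used in the proof.

In section 2 we fix notation and deduce the Main Theorem from a Main
Proposition. The nest is built in section 3, and the Main Proposition is
proved in section 4. Section 5 records the resulting description of the point
components of $K_f$ for an arbitrary polynomial.

\section{Definitions and preliminary results}

\noindent We use the Schwarz-Pick lemma and the following classical facts;
see \cite{Ah}, \cite{Be} and \cite{Mi}. Here $\rho_Y$ is the density of the
hyperbolic metric of curvature $-1$ on a plane domain $Y$, and $dA$ is
Euclidean area.
\begin{enumerate}
\item[(C1)] (Riemann-Hurwitz) A proper holomorphic map of degree $D$ between
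bounded simply connected domains has $D-1$ critical points, counted with
multiplicity.
\item[(C2)] (Koebe) If $P$ is a bounded simply connected domain, then
$1/\dist(z,\partial P)\leqslant 2\rho_P(z)$ for $z\in P$.
\item[(C3)] (Gauss-Bonnet) If $Y$ is the Riemann sphere with $N\geqslant3$
points removed, then $\int_Y\rho_Y^2\,dA=2\pi(N-2)$.
\end{enumerate}

Fix $R>0$ such that $|f(z)|\geqslant2|z|$ whenever $|z|\geqslant R$, and put
$$U_0=\{|z|<R\},\qquad U_n=f^{-n}(U_0).$$
Then $\overline{U_{n+1}}\subset U_n$ and $K_f=\bigcap_n U_n$. A \emph{piece
of depth $n$} is a component of $U_n$. There are finitely many pieces of each
depth, and they are simply connected by the maximum principle. A piece of
depth $n\geqslant1$ is mapped by $f$ properly onto a piece of depth $n-1$.
If two distinct pieces meet, then their depths differ and the closure of the
deeper one lies in the other.

For $x\in K_f$, let $P_n(x)$ be the piece of depth $n$ containing $x$. A
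decreasing intersection of continua is connected, so
$$K_f(x)=\bigcap_nP_n(x)=\bigcap_n\overline{P_n(x)} .$$
By compactness it follows that $f(K_f(x))=K_f(f(x))$.

\begin{definition}
Let $P$ be a piece of depth $n$. For $0\leqslant j<n$, let $e_j$ be the number
of critical points of $f$ in $f^j(P)$, counted with multiplicity. We set
$$\kappa(P,t)=e_0+\cdots+e_{t-1}\quad(0\leqslant t\leqslant n),
\qquad \kappa(P)=\kappa(P,n).$$
\end{definition}

Let $b=d-1$. The count $\kappa$ has the following properties.
\begin{enumerate}
\item[(K1)] $\kappa(P,t+t')=\kappa(P,t)+\kappa(f^t(P),t')$ and
$\kappa(P,t)\leqslant bt$. If $P'\subset P$, then
$\kappa(P',t)\leqslant\kappa(P,t)$.
\item[(K2)] The map $f^t|_P$ has at most $\kappa(P,t)$ critical values, and
its degree is at most $2^{\kappa(P,t)}$.
\end{enumerate}
The bound on the degree holds because, by (C1), $f$ has degree
$1+e_j\leqslant2^{e_j}$ on $f^j(P)$. The rest is immediate from the
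definition.

The next lemma is the standard property of first entry maps.

\begin{lemma}\label{entry}
Let $Q$ be a piece of depth $s$ and let $y\in K_f$. Suppose that $t$ is the
least positive integer with $f^t(y)\in Q$, and put $V=P_{s+t}(y)$. Then
$f^t(V)=Q$, the pieces $f^j(V)$ with $0<j<t$ are disjoint from $Q$, and
$\kappa(V,t)\leqslant b$.
\end{lemma}

\begin{proof}
Clearly $f^t(V)=Q$. For $0<j<t$, the piece $f^j(V)$ is deeper than $Q$ and
contains $f^j(y)\notin Q$, so it misses $Q$. If $f^i(V)$ met $f^j(V)$ for
some $0\leqslant i<j<t$, then $f^{t-j+i}(V)$ would meet $Q$, although
$0<t-j+i<t$. Hence $V,f(V),\ldots,f^{t-1}(V)$ are pairwise disjoint, and
together they contain at most $b$ critical points, counted with multiplicity.
\end{proof}

The Main Theorem is a consequence of the following statement.

\begin{mainprop}
Let $K$ be a component of $K_f$ such that none of $K,f(K),f^2(K),\ldots$ is a
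periodic critical component. Then $K$ is a point.
\end{mainprop}

\begin{proof}[Proof of the Main Theorem]
If every critical component is aperiodic, the Main Proposition shows that
$K_f$ is totally disconnected. So is $J_f$. Since a Julia set is nonempty,
compact and without isolated points \cite{Mi}, $J_f$ is a Cantor set.

Conversely, a Cantor set does not separate the plane. So if $J_f$ is a Cantor
set, then $K_f=J_f$ has empty interior and its components are points. A
periodic critical component would be a periodic critical point. Such a point
is superattracting and lies in the interior of $K_f$, a contradiction.
\end{proof}

\section{A nest of second returns}

\noindent Throughout sections 3 and 4, $K$ is a component satisfying the
hypothesis of the Main Proposition. We fix $x\in K$ and write
$$x_t=f^t(x),\qquad P_n=P_n(x).$$
All the combinatorial information that we need is in the next proposition.

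\begin{prop}\label{nest}
There are a constant $M\geqslant1$ and depths $n_1<n_2<\cdots$ such that
$$\kappa(P_{n_k})\leqslant Mk\quad\text{and}\quad
\kappa(P_{n_{k+1}},n_k)\leqslant M\qquad\text{for all }k\geqslant1 .$$
\end{prop}

If $\kappa(P_n)$ is bounded along a subsequence, that subsequence has both
properties. For the rest of this section we may therefore assume that
\begin{equation}\label{infty}
\kappa(P_n)\to\infty\quad\text{as }n\to\infty .
\end{equation}
Then $K$ is wandering. Indeed, suppose that $f^a(K)$ is periodic. By
hypothesis its cycle contains no critical point, so for some $s$ the pieces of
depth $s$ around the components of the cycle contain none either. Thus
$f^j(P_n)$ is free of critical points for $a\leqslant j\leqslant n-s$. This
gives $\kappa(P_n)\leqslant b(a+s)$, contrary to \eqref{infty}.

\begin{definition}
A piece is \emph{frequent} if it contains $x_t$ for infinitely many $t$. We
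denote by $\Omega$ the set of $y\in K_f$ such that $P_n(y)$ is frequent for
every $n$.
\end{definition}

There are frequent pieces of every depth. The image of a frequent piece of
positive depth is frequent, so $f(\Omega)\subset\Omega$. A point outside
$\Omega$ lies in no frequent piece of sufficiently large depth. As there are
only finitely many critical points, we can fix $s_0$ such that
\begin{equation}\label{s0}
\text{every critical point in a frequent piece of depth $\geqslant s_0$
belongs to $\Omega$.}
\end{equation}

Let $Q$ be a frequent piece of depth $s\geqslant s_0$, and let
$t_1<t_2<\cdots$ be all the positive times $t$ with $x_t\in Q$. Put
$$r(Q)=\min_i\,(t_{i+1}-t_i),\qquad
V_i=P_{s+t_{i+1}-t_i}(x_{t_i})\subset Q .$$
By Lemma \ref{entry}, every point of $V_i$ first returns to $Q$ at time
$t_{i+1}-t_i$, which we call the \emph{return time} of $V_i$. If two of the
$V_i$ meet, they have the same return time, hence the same depth, and so they
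coincide.

\begin{lemma}\label{returns}
The sequence $V_1,V_2,\ldots$ takes only finitely many values, and it is not
eventually constant.
\end{lemma}

\begin{proof}
Given $i$, let $l$ be the first positive time with $x_l\in V_i$, and let $n$
be $l$ plus the depth of $V_i$. Applying Lemma \ref{entry} to the two maps
$P_n\to V_i\to Q$, we get
$$\kappa(P_n)\leqslant 2b+\kappa(Q).$$
By \eqref{infty} this bounds $n$ independently of $i$. So the $V_i$ have
bounded depth, and there are finitely many of them.

Now suppose that $V_i=V$ for all $i\geqslant i_0$. Let $q$ be the return time
of $V$, let $g=f^q|_V:V\to Q$, and consider
$$X=(\Omega\cap Q)\cup\{x_{t_i}\mid i\geqslant i_0\}.$$
For $y\in\Omega\cap Q$, the frequent piece $P_{s+q}(y)\subset Q$ contains some
$x_{t_i}$ with $i\geqslant i_0$, and therefore equals $V$. It follows that
$X\subset V$ and $g(X)\subset X$. A critical value of $g$ has the form
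$f^{q-j}(c)$, where $0\leqslant j<q$ and $c$ is a critical point in the
frequent piece $f^j(V)$. By \eqref{s0}, it lies in $\Omega\cap Q\subset X$.

We show by induction on $j\geqslant0$ that $X$ lies in a single piece
$W\subset Q$ of depth $s+jq$. For $j=0$ take $W=Q$. Given $W$, the set
$g^{-1}(W)$ is a union of pieces of depth $s+(j+1)q$, say $\nu$ of them. It
contains $X$ and all critical points of $g$. Counting these critical points
by (C1), once in the $\nu$ pieces and once in $V$, gives
$\deg g-\nu=\deg g-1$. Hence $\nu=1$, which completes the induction.

So $x_{t_{i_0}}$ and $x_{t_{i_0}+q}$ lie in the same component of $K_f$. This
is impossible, because $K$ is wandering.
\end{proof}

\begin{lemma}\label{double}
For every frequent piece $Q$ of depth $s\geqslant s_0$, there are an integer
$q$ and a frequent piece $Q'\subset Q$ of depth $s+q$ such that
$$f^q(Q')=Q,\qquad \kappa(Q',q)\leqslant2b,\qquad
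2r(Q)\leqslant q\leqslant r(Q').$$
\end{lemma}

\begin{proof}
By Lemma \ref{returns}, there are disjoint pieces $A$ and $B$ such that
$(V_i,V_{i+1})=(A,B)$ for infinitely many $i$. Let $\alpha$ and $\beta$ be
their return times, and put $q=\alpha+\beta\geqslant2r(Q)$. For infinitely
many of these $i$, the point $x_{t_i}$ lies in one and the same piece $Q'$ of
depth $s+q$. Then $Q'$ is frequent, and
$$Q'\subset A,\qquad f^\alpha(Q')=B,\qquad f^\beta(B)=Q .$$
By (K1) and Lemma \ref{entry},
$\kappa(Q',q)\leqslant\kappa(A,\alpha)+\kappa(B,\beta)\leqslant2b$.

A point of $Q'$ makes its first return to $Q$ at time $\alpha$ and its second
at time $q$. The first return is in $B$, which is disjoint from $Q'$. So the
point cannot come back to $Q'$ before time $q$, and $r(Q')\geqslant q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nest}]
Start with a frequent piece $Q_0$ of depth $s_0$ and apply Lemma \ref{double}
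repeatedly. We obtain frequent pieces $Q_0\supset Q_1\supset\cdots$ and
integers $q_k$ such that, for $k\geqslant1$,
$$f^{q_k}(Q_k)=Q_{k-1},\qquad\kappa(Q_k,q_k)\leqslant2b,\qquad
q_{k+1}\geqslant2r(Q_k)\geqslant2q_k .$$
The depth $s_k$ of $Q_k$ therefore satisfies
$$s_k=s_0+q_1+\cdots+q_k\leqslant s_0+q_{k+1}.$$
Let $l_k$ be the first positive time with $x_{l_k}\in Q_k$, and put
$n_k=l_k+s_k$. Since the $Q_k$ are nested, $l_k\leqslant l_{k+1}$. Thus
$n_k<n_{k+1}$, and moreover
$$n_k\leqslant l_{k+1}+q_{k+1}+s_0\leqslant n_{k+1}.$$
Take $M=b(s_0+3)$. Following the chain
$P_{n_k}\to Q_k\to\cdots\to Q_0\to U_0$ and using Lemma \ref{entry} for the
first step, we find
$$\kappa(P_{n_k})\leqslant b+2bk+bs_0\leqslant Mk .$$
Following $P_{n_{k+1}}\to Q_{k+1}\to Q_k$ and then $s_0$ more iterates of $f$,
we find
$$\kappa(P_{n_{k+1}},n_k)\leqslant
\kappa(P_{n_{k+1}},\,l_{k+1}+q_{k+1}+s_0)\leqslant b+2b+bs_0=M .$$
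\end{proof}

\section{Proof of the Main Proposition}

\noindent For $m>n$, let
$$S(n,m)=\int_{P_m}\frac{dA(z)}{\dist(z,\partial P_n)^2}.$$
We first bound this integral from above. The point of the estimate is that
only the degree on the inner piece $P_m$ occurs in it. The outer piece enters
through the number of critical values.

\begin{lemma}\label{area}
There is a constant $C_1$, depending only on $f$ and $R$, such that
$$S(n,m)\leqslant C_1\,2^{\kappa(P_m,n)}\bigl(\kappa(P_n)+1\bigr)
\qquad\text{for all }m>n .$$
\end{lemma}

\begin{proof}
Let $Y_0=\C-\{R,-R\}$. The compact set $\overline{U_1}$ is at a positive
hyperbolic distance in $Y_0$ from $Y_0-U_0$. By the Schwarz-Pick lemma, there
is $\tau\in(0,1)$ such that every holomorphic map $p:\D\to Y_0$ with
$p(0)\in U_1$ sends $\D_\tau=\{|\xi|<\tau\}$ into $U_0$.

Let $E$ be the set of critical values of $g=f^n|_{P_n}:P_n\to U_0$, and let
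$Y=Y_0-E$. Take $z\in P_m$ with $g(z)\notin E$, and a universal covering
$p:\D\to Y$ with $p(0)=g(z)$. Since $m>n$, we have $g(z)\in U_1$, so
$p(\D_\tau)\subset U_0-E$. Over $U_0-E$ the map $g$ is an unbranched covering.
Hence there is a holomorphic $\varphi:\D_\tau\to P_n$ with $g\circ\varphi=p$
and $\varphi(0)=z$. We have
$$\rho_{P_n}(z)\,|\varphi'(0)|\leqslant\frac2\tau,\qquad
\rho_Y(g(z))\,|g'(z)|\,|\varphi'(0)|=\rho_Y(p(0))\,|p'(0)|=2 .$$
Together with (C2), this gives
$$\frac1{\dist(z,\partial P_n)}\leqslant2\rho_{P_n}(z)
\leqslant\frac2\tau\,\rho_Y(g(z))\,|g'(z)|$$
for all but finitely many $z\in P_m$. Square and integrate over $P_m$. Since
$Y$ is a sphere with $\#E+3$ punctures, (C3) yields
$$S(n,m)\leqslant\frac4{\tau^2}\,\deg(f^n|_{P_m})\int_Y\rho_Y^2\,dA
=\frac{8\pi}{\tau^2}\,\deg(f^n|_{P_m})\,(\#E+1).$$
The lemma now follows from (K2), with $C_1=8\pi/\tau^2$.
\end{proof}

From now on suppose, for a contradiction, that $K$ is not a point. After
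conjugating $f$ by a rotation, we may assume that the projection of $K$ to the
real axis is an interval $I$ of positive length. For $u\in I$, let $\zeta(u)$
be the highest point of $K$ with real part $u$, and set
$$h_n(u)=\min\{v>0\mid \zeta(u)+iv\notin P_n\},\qquad
w_n=\int_I\frac{du}{h_n(u)} .$$
The function $h_n$ is Borel, because $\operatorname{Im}\zeta$ is upper
semicontinuous and the upward distance from $z\in P_n$ to $\partial P_n$ is
lower semicontinuous in $z$. Since $\overline{P_{n+1}}\subset P_n$, we have
$0<h_{n+1}<h_n$.

\begin{lemma}\label{width}
We have $w_n\to\infty$, and $w_n\leqslant C_2\,2^{\kappa(P_n)}$ for a constant
$C_2$ independent of $n$.
\end{lemma}

\begin{proof}
If $h_n(u)>v>0$ for all $n$, then $\zeta(u)+iv\in\bigcap_nP_n=K$, contrary to
the choice of $\zeta(u)$. So $h_n$ decreases to $0$ pointwise, and
$w_n\to\infty$ by monotone convergence.

Let $\delta=\dist(K_f,\partial U_0)>0$. The image under $f^n$ of the segment
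from $\zeta(u)$ to $\zeta(u)+ih_n(u)$ joins $K_f$ to $\partial U_0$, so its
length is at least $\delta$. By the Cauchy-Schwarz inequality,
$$\frac{\delta^2}{h_n(u)}\leqslant
\int_0^{h_n(u)}|(f^n)'(\zeta(u)+iv)|^2\,dv .$$
Integrating over $I$ and using (K2), we get
$$\delta^2w_n\leqslant\int_{P_n}|(f^n)'|^2\,dA
=\pi R^2\deg(f^n|_{P_n})\leqslant\pi R^2\,2^{\kappa(P_n)} .$$
\end{proof}

\begin{lemma}\label{growth}
For all $m>n$, we have $w_n^2\leqslant S(n,m)\,(w_m-w_n)$.
\end{lemma}

\begin{proof}
For $0<v<h_m(u)$, the point $\zeta(u)+iv$ lies in $P_m$, at distance at most
$h_n(u)-v$ from $\partial P_n$. Therefore
$$S(n,m)\geqslant\int_I\int_0^{h_m(u)}\frac{dv}{(h_n(u)-v)^2}\,du
=\int_I\frac{h_m}{h_n(h_n-h_m)}\,du .$$
Now apply the Cauchy-Schwarz inequality to the identity
$$\frac1{h_n}=\left(\frac{h_m}{h_n(h_n-h_m)}\right)^{1/2}
\left(\frac1{h_m}-\frac1{h_n}\right)^{1/2}.$$
\end{proof}

\begin{proof}[Proof of the Main Proposition]
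Take $M$ and $n_k$ from Proposition \ref{nest}, and put $a_k=w_{n_k}$. By
Lemma \ref{width},
\begin{equation}\label{upper}
a_k\to\infty\quad\text{and}\quad a_k\leqslant C_2\,2^{Mk}.
\end{equation}
By Lemma \ref{area}, $S(n_k,n_{k+1})\leqslant Ck$ with $C=C_12^M(M+1)$. So
Lemma \ref{growth} gives
\begin{equation}\label{ratio}
\frac{a_{k+1}}{a_k}\geqslant1+\frac{a_k}{Ck}.
\end{equation}
For large $k$ we have $a_k\geqslant2C$, and then
$a_{k+1}/a_k\geqslant(k+2)/k$. This says that $a_k/(k(k+1))$ is eventually
nondecreasing, so $a_k/k\to\infty$. Using \eqref{ratio} again, we see that
$a_{k+1}/a_k\to\infty$. This contradicts the exponential bound in
\eqref{upper}. Hence $K$ is a point.
\end{proof}

\section{Wandering components of filled-in Julia sets}

\noindent The Main Proposition concerns the orbit of one component and assumes
nothing about the others. It therefore also gives the stronger result of
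\cite[section 5]{QY}.

\begin{Theorem}
Let $f$ be any polynomial of degree $d\geqslant2$, and let $K$ be a component
of $K_f$.

(1) If $K$ is wandering, then it is a point.

(2) If $K$ is eventually mapped into a cycle of components, then it is a point
if and only if this cycle contains no critical point.
\end{Theorem}

\begin{proof}
Part (1) and the ``if'' in part (2) are contained in the Main Proposition.
Suppose that $K$ is a point and that $f^n(K)$ is a periodic critical
component. Then $f^n(K)$ is a single superattracting periodic point. It is
interior to $K_f$, so it cannot be a component of $K_f$.
\end{proof}

\begin{corollary}
The filled-in Julia set of a polynomial has at most countably many components
with more than one point.
\end{corollary}

\begin{proof}
By the Theorem, such a component is mapped by an iterate of $f$ onto a
critical component. It therefore meets the countable set of iterated preimages
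of critical points.
\end{proof}

\begin{remark}
The puzzle of section 2 is built from preimages of a round disk, and a piece
may contain several critical points, escaping or not. This is why no
normalization of the critical components was needed. The only choice that
depends on the critical orbits is that of $s_0$ in \eqref{s0}.
\end{remark}

\end{document}
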